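# Pisot numbers and the exact regularity of Thompson–Stein groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal regularity of actions on one-manifolds for all Bieri–Strebel groups $F(\ell;A,\Lambda)$ and $T(\ell;A,\Lambda)$. A faithful $C^1$ action exists if and only if $\Lambda$ is generated by a Pisot number $\lambda$ and, up to scaling, $A\subset\mathbb Z[\lambda^{\pm1}]$. If moreover $\lambda$ is irrational, a faithful $C^{1+\alpha}$ action exists if and only if $\alpha<\log(1/\eta)/\log\lambda$, where $\eta$ is the largest modulus of another Galois conjugate of $\lambda$. In particular, Stein's group $T(2,3)$ has no nontrivial $C^1$ action on the circle. We also obtain finitely presented simple groups with transcendental critical regularities, and these regularities are dense in $[1,2]$.

## 1. Introduction

Let $\Lambda\ne1$ be a subgroup of $\mathbb R_{>0}$, let $A\neq0$ be a subgroup of $\mathbb R$ with $\Lambda A=A$, and let $0<\ell\in A$. The group $T=T(\ell;A,\Lambda)$ consists of the orientation-preserving piecewise linear (PL) homeomorphisms of $\mathbb R/\ell\mathbb Z$ that preserve $A/\ell\mathbb Z$, have slopes in $\Lambda$, and have finitely many breakpoints, all in $A/\ell\mathbb Z$. The stabilizer of $0$ is $F=F(\ell;A,\Lambda)$. Its second derived subgroup $F''$ is infinite and simple [BS, St].

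Thompson's groups correspond to $(1;\mathbb Z[1/2],2^{\mathbb Z})$. The Thompson–Stein groups $F(n_1,\dots,n_p)$ and $T(n_1,\dots,n_p)$ correspond to $\ell=1$, $\Lambda=\langle n_1,\dots,n_p\rangle$ and $A=\mathbb Z[1/(n_1\cdots n_p)]$, where the integers $n_i$ are multiplicatively independent.

### Previous results

Ghys and Sergiescu [GSe] proved that Thompson's group $T$ is conjugate to a group of $C^\infty$ diffeomorphisms. Liousse [Li] asked whether the Thompson–Stein groups are smoothable. For $p\ge2$, the following was known.

* The group $T(2,n_2,\dots,n_p)$ has no faithful $C^k$ action on the circle for large $k$ (Liousse [Li]).
* The same holds for $k=2$ (Bonatti–Lodha–Triestino [BLT]).
* The group $F(n_1,\dots,n_p)$ has no faithful $C^r$ action on the line for any $r>1$ (Brum–Matte Bon–Rivas–Triestino [BMRT]).

The $C^1$ case was left open, and is posed explicitly for $T(2,3)$ in [BLT, §4]. That paper also records Navas's general problem of finding obstructions to smooth actions of PL groups.

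The *critical regularity* of a group on a manifold $M$ is the supremum of the $r$ for which it embeds in $\mathrm{Diff}^r(M)$. On the circle and the interval, every $r\ge1$ occurs for a finitely generated group, by Kim and Koberda [KK]; see also [MW]. Chang, Kim and Koberda [CKK, Question 6.13] ask which values occur for finitely presented groups. To my knowledge, the finite values $r>1$ previously known to occur are the numbers $1+1/d$ with $d\in\mathbb N$, realized by nilpotent groups; see [EK] and its references.

### New results

A *Pisot number* is an algebraic integer $\lambda>1$ whose other conjugates have modulus less than $1$. The integers $\ge2$ are included. We say that $(A,\Lambda)$ is of *Pisot type* if $\Lambda=\lambda^{\mathbb Z}$ for a Pisot number $\lambda$ and $A\subset c\,\mathbb Z[\lambda^{\pm1}]$ for some $c>0$. For an irrational Pisot number put
$$\eta=\max\{|\lambda'|:\lambda'\ne\lambda\text{ a conjugate of }\lambda\},\qquad \alpha(\lambda)=\frac{\log(1/\eta)}{\log\lambda}.$$
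The norm of $\lambda$ is a nonzero integer, so $0<\alpha(\lambda)\le1$. Hölder and bounded variation conditions are understood locally, and Hölder exponent $1$ means Lipschitz.

**Theorem A.** *Let $(\ell;A,\Lambda)$ be arbitrary, and let $M$ be a connected one-manifold.*

1. *If $(A,\Lambda)$ is not of Pisot type, every $C^1$ action of $F''$ on $M$ is trivial.*
2. *If $(A,\Lambda)$ is of Pisot type and $\lambda$ is irrational, every action of $F''$ on $M$ of class $C^{1+\alpha(\lambda)}$ or $C^{1+\mathrm{bv}}$ is trivial.*
3. *Under the hypotheses of (2), for each $\alpha<\alpha(\lambda)$ the group $T$ is topologically conjugate to a group of $C^{1+\alpha}$ circle diffeomorphisms.*

In the remaining case $\lambda$ is an integer, and the Ghys–Sergiescu construction gives a $C^\infty$ conjugate of $T$ (see §5). So the classification is complete.

A *Perron number* is an algebraic integer $\lambda>1$ whose other conjugates have modulus less than $\lambda$. Write $T_\lambda=T(1;\mathbb Z[\lambda^{\pm1}],\lambda^{\mathbb Z})$, and define $F_\lambda$ similarly.

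**Theorem B.** *Let $\lambda$ be a Perron number, for instance a Pisot number.*

1. *If $\Lambda=\lambda^{\mathbb Z}$ and $A\subset\mathbb Z[\lambda^{\pm1}]$, then $F$ and $T$ are finitely presented.*
2. *The commutator subgroup $T_\lambda'$ is simple. If $\lambda^{-1}$ is not a conjugate of $\lambda$, it has finite index in $T_\lambda$.*

Special cases of Theorem B were known, notably for integers [St] and for certain quadratic numbers [Cl, BNR, Wi].

**Corollary C.** *No Thompson–Stein group with $p\ge2$ has a faithful $C^1$ action on a connected one-manifold. Every $C^1$ action of the simple group $T(2,3)$ on the circle is trivial.*

This follows from Theorem A(1), because $\Lambda$ is not cyclic.

**Corollary D.** *Let $1\le b\le a$ be integers and let $\lambda>1$ solve $\lambda^2=a\lambda+b$. Then $T_\lambda'$ is a finitely presented simple group, and its critical regularity on the circle is*
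$$2-\frac{\log b}{\log\lambda}.$$
*These numbers are dense in $[1,2]$, and they are transcendental when $b\geq2$. The finitely presented group $F_\lambda$ has the same critical regularity on the interval, the line and the circle.*

*Proof.* We have $a<\lambda<a+1$, and the other conjugate is $-b/\lambda$. So Theorems A and B apply, with $\eta=b/\lambda$; note that $F_\lambda''\le T_\lambda'$. For density take $b=\lfloor a^t\rfloor$ with $0<t<1$ and let $a\to\infty$. No positive power of $\lambda$ is rational. Hence for $b\ge2$ the ratio $\log b/\log\lambda$ is irrational, and so transcendental by the Gelfond–Schneider theorem. ∎

For example, the golden ratio Thompson groups act faithfully in every class $C^{2-\varepsilon}$, but not in class $C^2$.

In §2 we encode a differentiable action by a measure on $\mathbb R$ that gives very large mass to small intervals at $0$. Outside the Pisot case, a local limit theorem shows that $0$ must behave like a typical point, which is a contradiction (§3). The Fourier products used there come from the work of Erdős and Salem on Bernoulli convolutions. Section 4 uses distortion estimates on average, in the spirit of [DKN]. Section 5 extends the Ghys–Sergiescu construction, using an estimate modelled on the bunching argument for stable holonomies. Section 6 proves Theorem B.

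Throughout, $\tau_a(x)=x+a$, $\|x\|$ is the distance from $x$ to $\mathbb Z$, and $C$ denotes a constant that may change from line to line.

## 2. From actions to measures

Let $A_0$ be the subgroup generated by the elements $(\lambda-1)a$ with $\lambda\in\Lambda$ and $a\in A$. It is $\Lambda$-invariant and dense in $\mathbb R$. Put
$$\Gamma=\{x\mapsto\lambda x+a:\lambda\in\Lambda,\ a\in A_0\}.$$
We use the *Bieri–Strebel criterion* [BS; St, Appendix]. Two intervals with endpoints in $A$ are related by a PL homeomorphism with slopes in $\Lambda$ and breakpoints in $A$ if and only if their lengths are congruent modulo $A_0$.

Let $B\le F$ consist of the elements with compact support in $(0,\ell)$. The group $B'$ is nonabelian simple [BS, St]. Since $F'\le B$, it equals $F''$.

**Lemma 2.1.** *Let $U\subset(0,\ell)$ be an open interval and $J\subset U$ a compact interval. Every increasing continuous PL map $\phi:J\to U$ with breakpoints in $A$ and pieces in $\Gamma$ extends to an element of $F''$ supported in $U$.*

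*Proof.* Enlarge $J$ slightly so that its endpoints lie in $A$. We have $\phi(x)\equiv x \pmod{A_0}$ for $x\in A\cap J$. So the criterion extends $\phi$ to some $g\in B$ compactly supported in $U$. The same construction, applied to a suitable contraction in $\Gamma$, gives $k\in B$ supported in $U$ that moves the support of $g$ off $J$. Then $gkg^{-1}k^{-1}$ extends $\phi$. ∎

A group of homeomorphisms of an open interval is *locally moving* if, for each open subinterval $U$, the elements supported in $U$ have no common fixed point in $U$. By Lemma 2.1, $F''$ is locally moving. We use the first main theorem of [BMRT]:

> Every orientation-preserving $C^1$ action on $\mathbb R$, without global fixed points, of a locally moving group is semiconjugate either to its standard action or to a non-faithful action without global fixed points.

For a simple group the second alternative cannot occur.

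We now normalize coordinates. Choose $x_0\in A\cap(0,\ell)$ and a small positive $e\in A_0$, and use the coordinate $(x-x_0)/e$. This rescales $A$, which does not affect Theorem A. Until the end of §4 we may therefore assume that **$1\in A_0$, and $F''$ acts on an open interval $W\supset[-3,4]$.**

**Proposition 2.2.** *Suppose that $F''$ has a nontrivial $C^1$ action on a connected one-manifold. Then there is a $\tau_1$-invariant measure $\mu$ on $\mathbb R$, of full support and with $\mu([0,1))=1$, that has the following properties.*

**(M1)** *For each $\gamma\in\Gamma$ there is a locally bounded function $c_\gamma$, with at most countably many discontinuities, such that*
$$\mu(\gamma E)=\int_Ee^{c_\gamma}\,d\mu,\qquad c_{\gamma\delta}=c_\gamma\circ\delta+c_\delta,\qquad c_{\tau_1}=0.$$

**(M2)** *For each $\lambda\in\Lambda$, we have $\mu([0,\lambda t])/\mu([0,t])\to1$ as $t\downarrow0$.*

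**(M3)** *If the action is $C^{1+\mathrm{bv}}$, each $c_\gamma$ has locally bounded variation. If it is $C^{1+\alpha}$, then $\operatorname{osc}_Jc_\gamma\le C\mu(J)^\alpha$ for all closed intervals $J$ in a given compact set. Here $C$ depends on $\gamma$ and on that set.*

*Proof.* Call the action $\rho$. It preserves orientation because $F''$ is perfect.

Suppose first that the manifold is a circle. The group $F''$ has no nonabelian free subgroup [BSq], so it preserves a probability measure [Ma]. The rotation number is then a homomorphism, hence zero. It follows that the support of the measure is fixed pointwise.

In all cases we may thus restrict $\rho$ to an invariant open interval $X$ without global fixed points. By [BMRT] there is a monotone map $h:X\to W$ with $h\rho(g)=gh$ for all $g$. Since $F''$ acts minimally on $W$, the map $h$ is continuous and onto, and preimages of compact intervals are compact. Orient $X$ so that $h$ is nondecreasing.

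Choose $g\in F''$ equal to $\tau_1$ on $[-2,2]$. Consider the component of $X\setminus\operatorname{Fix}\rho(g)$ that contains $h^{-1}([-2,3])$. It has a coordinate, as regular as the action, in which $\rho(g)$ is the unit translation. Push Lebesgue measure in this coordinate forward by $h$. On $(-2,3)$ the result agrees with a unique $\tau_1$-invariant measure $\mu$. This measure has full support, and $\mu([0,1))=1$.

Define
$$c_\gamma(x)=\lim_{t\downarrow0}\log\frac{\mu(\gamma[x-t,x+t])}{\mu([x-t,x+t])}.$$
To study this limit near a point $x_1$, we may assume by periodicity that $x_1$ and $\gamma x_1$ lie in $[0,1)$. Choose $k\in F''$ equal to $\gamma$ near $x_1$. For $E$ near $x_1$,
$$\mu(\gamma E)=\int_{h^{-1}(E)}\rho(k)'.$$
So the limit exists. The number $e^{c_\gamma(x)}$ is the mean of $\rho(k)'$ on the fibre $h^{-1}(x)$, or its value there if the fibre is a point. In particular $c_\gamma(x)=\log\rho(k)'(\tilde x)$ for some $\tilde x\in h^{-1}(x)$. The map $x\mapsto\tilde x$ is increasing, and $\tilde y-\tilde x\le\mu([x,y])$ for $x<y$. This gives (M1) and (M3); the cocycle identity follows from the definition of $c_\gamma$.

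If $0$ is an atom of $\mu$, then (M2) is clear. Otherwise $h^{-1}(0)$ is a single point. Choose $k\in F''$ that, near $0$, is the identity on the left and $x\mapsto\lambda x$ on the right. The mean of $\rho(k)'$ on $h^{-1}([-t,0])$ is $1$. Its mean on $h^{-1}([0,t])$ is the ratio in (M2). By continuity of $\rho(k)'$, these means have the same limit. ∎

By (M2), for every $\lambda>1$ in $\Lambda$,
$$\log\mu([0,\lambda^{-N}])=o(N).\tag{2.1}$$
For $a\in A_0$ the function $c_{\tau_a}$ is $1$-periodic, since $\tau_a$ commutes with $\tau_1$. Hence
$$K(a)=\sup|c_{\tau_a}|$$
is finite. The function $K$ is even, subadditive and $1$-periodic.

## 3. The $C^1$ obstruction

**Proposition 3.1.** *Let $\mu$ be as in Proposition 2.2. Let $1<\lambda\in\Lambda$, and let $D\le A_0$ be a countable subgroup containing $1$. Then there is $\theta\ne0$ such that*
$$\sum_{k\ge0}\|\theta a\lambda^k\|^2<\infty\quad\text{for all }a\in D.\tag{3.1}$$

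*Proof.* Suppose that there is no such $\theta$. Write $\mathbf e(t)=e^{2\pi it}$ and $\varepsilon=1/(4\lambda)$.

**Step 1: random digits.** Choose a smooth even function $\psi\ge0$ on $\mathbb R/\mathbb Z$, supported in $\{\|\theta\|\le\varepsilon/2\}$, with $\int\psi^2=1$. Then $p_1(k)=\hat\psi(k)^2$ is a symmetric probability measure on $\mathbb Z$. All its moments are finite, and its characteristic function is $\psi*\psi$.

Choose a symmetric probability measure $p_2$ of full support on $D$, with
$$p_2(0)\ge\tfrac12,\qquad \sum_a p_2(a)\big(K(a)+e^{|a|}\big)<\infty.$$
Put $p=p_1*p_2$. All moments of $p$ are finite, and $\sum p(a)K(a)<\infty$. Its characteristic function $\hat p(\theta)=\sum p(a)\mathbf e(a\theta)$ satisfies
$$\hat p(\theta)=0\ \text{ if }\|\theta\|>\varepsilon,\qquad 0\le\hat p(\theta)\le1-8p_2(a)\|a\theta\|^2\ \text{ for all }a\in D.$$
By our assumption, the products
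$$\Pi_n(\theta)=\prod_{k=0}^{n-1}\hat p(\lambda^k\theta)$$
decrease to $0$ for every $\theta\neq0$. By Dini's theorem, the convergence is uniform on compact subsets of $\mathbb R\setminus\{0\}$.

Let $\xi_1,\xi_2,\dots$ be independent with law $p$. The variable $Y=\sum_{j\ge1}\lambda^{-j}\xi_j$ has finite moments. So its characteristic function
$$\Phi(\theta)=\prod_{j\ge1}\hat p(\lambda^{-j}\theta)$$
is smooth, and it is even and nonnegative. If $|\theta|>1/4$, some $j\geq1$ satisfies $\varepsilon<\lambda^{-j}|\theta|\le1/4$, so $\Phi(\theta)=0$. Hence $Y$ has a Schwartz density $f(x)=\int\Phi(\theta)\mathbf e(\theta x)\,d\theta$, and $f(0)>0$.

Write $g_a(x)=\lambda x+a$. The self-similarity of $Y$ and the symmetry of $p$ give
$$f(x)=\lambda\sum_{a\in D}p(a)f(g_ax).\tag{3.2}$$

**Step 2: a local limit theorem.** Put $X_0=0$ and $X_{n+1}=\lambda X_n+\xi_{n+1}$. Let $\sigma_n$ be the law of $X_n$ multiplied by $\lambda^n/f(0)$.

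Let $\varphi(x)=\int w(\theta)\mathbf e(\theta x)\,d\theta$, where $w$ is smooth and supported in $[-R,R]$. We claim that
$$\Big|\int\varphi\,d\sigma_n\Big|\le C_R\sup|w|,\qquad \int\varphi\,d\sigma_n\longrightarrow w(0)=\int\varphi\,dx.\tag{3.3}$$

We have $f(0)\int\varphi\,d\sigma_n=\lambda^n\int w\,\Pi_n$. For $n\ge1$, the function $\Pi_n$ vanishes outside the sets
$$S_{n,j}=\{\theta:|\theta-j|\le\varepsilon,\ \|\lambda^k\theta\|\le\varepsilon\text{ for }0\le k<n\},\qquad j\in\mathbb Z.$$
Let $d$ be the distance between two points of $S_{n,j}$, so that $d\le2\varepsilon$. If $\lambda^kd\le2\varepsilon$ and $k+1<n$, then $\lambda^{k+1}d\le1/2$, and therefore $\lambda^{k+1}d=\|\lambda^{k+1}d\|\le2\varepsilon$. By induction,
$$\operatorname{diam}S_{n,j}\le\lambda^{-n}/2.$$

This proves the bound in (3.3). It also shows that the contribution of each $j\ne0$ tends to zero, because $\Pi_n\to0$ uniformly on $[j-\varepsilon,j+\varepsilon]$. For large $n$, the contribution of $j=0$ is
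$$\int_{-1/2}^{1/2}w(\lambda^{-n}v)\prod_{i=1}^n\hat p(\lambda^{-i}v)\,dv.$$
This tends to $w(0)\int\Phi=w(0)f(0)$, which proves (3.3).

**Step 3: a Markov chain started at $0$.** Give $D$ the discrete topology, and define measures on $\mathbb R\times D$ by
$$\omega_n(dx,a)=\lambda p(a)f(g_ax)\,\sigma_n(dx),\qquad \omega(dx,a)=\lambda p(a)f(g_ax)\,dx.$$
By (3.2), the first marginal of $\omega_n$ is $f\sigma_n$. The image of $\omega_n$ under $(x,a)\mapsto g_ax$ is $f\sigma_{n+1}$. Since $f\sigma_0=\delta_0$, all these measures are probability measures. For $\omega$, both the first marginal and the image equal $f\,dx$.

Apply (3.3) to the functions $f(g_ax)\mathbf e(sx)$ with $s\in\mathbb R$. By Lévy's continuity theorem, $\omega_n\to\omega$ weakly on each $\mathbb R\times\{a\}$, and hence on $\mathbb R\times D$. Applying (3.3) to $f(g_ax)$ and to $x^2f(x)$ gives, uniformly in $n$ and $a$,
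$$\omega_n(\mathbb R\times\{a\})\le Cp(a),\qquad\int x^2\,d\omega_n\le C.\tag{3.4}$$

**Step 4: comparing $0$ with a typical point.** Put
$$u_m(x)=\log\mu([x,x+\lambda^{-m}]),\qquad \Delta_m(x,a)=u_{m-1}(g_ax)-u_m(x)\quad(m\geq1).$$
Each $u_m$ is bounded. The number $e^{\Delta_m(x,a)}$ is the $\mu$-mean of $e^{c_{g_a}}$ on $[x,x+\lambda^{-m}]$.

The cocycle identity gives
$$c_{g_0}(x+1)-c_{g_0}(x)=c_{\tau_\lambda}(\lambda x),\qquad c_{g_a}(x)=c_{\tau_a}(\lambda x)+c_{g_0}(x).$$
Consequently $|\Delta_m(x,a)|\le C(1+|x|)+K(a)$. By (3.4), this bound is uniformly integrable with respect to the measures $\omega_n$.

If $c_{g_a}$ is continuous at $x$, then $\Delta_m(y,a)\to c_{g_a}(x)$ as $m\to\infty$ and $y\to x$. This applies to $\omega$-almost every $(x,a)$. The extended continuous mapping theorem and uniform integrability give
$$\lim_{m,n\to\infty}\int\Delta_m\,d\omega_n=\lim_{m\to\infty}\int\Delta_m\,d\omega=\int c_{g_a}(x)\,d\omega=:\chi.$$
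The integrals on the left are also uniformly bounded.

By Step 3, the following sums telescope:
$$\sum_{n=0}^{N-1}\int\Delta_{N-n}\,d\omega_n=\int u_0f\,d\sigma_N-u_N(0),$$
$$\sum_{m=1}^{N}\int\Delta_m\,d\omega=\int u_0f\,dx-\int u_Nf\,dx.$$
Both sums equal $N\chi+o(N)$. The first identity and (2.1) give $\chi=0$. On the other hand, $\sum_{k\in\mathbb Z}f(x+k)$ is bounded, so Jensen's inequality and Fubini's theorem give
$$\int u_Nf\,dx\le\log\int\mu([x,x+\lambda^{-N}])f(x)\,dx\le-N\log\lambda+C.$$
The second identity therefore gives $\chi\ge\log\lambda$, a contradiction. ∎

**Proof of Theorem A(1).** Suppose that a nontrivial $C^1$ action exists, and let $1<\lambda\in\Lambda$. Pisot's theorem [Sa, Chapter I] states that if $t\ne0$ and $\sum_k\|t\lambda^k\|^2<\infty$, then $\lambda$ is a Pisot number and $t\in\mathbb Q(\lambda)$.

Apply Proposition 3.1 with $D=\mathbb Z+\mathbb Za$, for each $a\in A_0$. We find that $\lambda$ is Pisot and that $A_0\subset\mathbb Q(\lambda)$.

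Since $\Lambda\subset A_0$, all elements of $\Lambda$ greater than $1$ are Pisot numbers of bounded degree. Only finitely many such numbers lie in $(1,2]$, because their minimal polynomials have bounded coefficients. Hence $\Lambda$ is discrete, and so cyclic. Let $\lambda>1$ now be its generator.

The group $A_0$ is countable, so (3.1) holds with $D=A_0$ for some $\theta\neq0$. Write the minimal polynomial of $\lambda$ as $Q(X)=(X-\lambda)\sum q_iX^i$, with $q_i\in\mathbb Z[\lambda]$. Fix $a\in A_0$, and let $z_k$ be a nearest integer to $\theta a\lambda^k$.

The errors $z_k-\theta a\lambda^k$ tend to zero, so the integers $z_k$ eventually satisfy the linear recurrence defined by $Q$. Thus $w_k=\sum q_iz_{k+i}\in\mathbb Z[\lambda]$ satisfies $w_{k+1}=\lambda w_k$ for large $k$. The sequence $w_k-Q'(\lambda)\theta a\lambda^k$ is eventually geometric with ratio $\lambda$ and tends to zero, so it eventually vanishes.

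We conclude that $Q'(\lambda)\theta A_0\subset\mathbb Z[\lambda^{\pm1}]$. As $(\lambda-1)A\subset A_0$, the pair $(A,\Lambda)$ is of Pisot type. ∎

## 4. The obstruction at the critical exponent

We prove Theorem A(2). Let $\Lambda=\lambda^{\mathbb Z}$ with $\lambda$ an irrational Pisot number. Suppose that a nontrivial action exists, and let $\mu$ be given by Proposition 2.2. Note that $\mathbb Z[\lambda]\subset A_0$. We shall contradict the following lemma.

**Lemma 4.1.** *For each $R$, only finitely many $s\in A_0\cap[0,1)$ satisfy $\operatorname{osc}c_{\tau_s}\le R$.*

*Proof.* The $\mu$-mean of $e^{c_{\tau_s}}$ on $[0,1)$ is $1$, so such an $s$ has $K(s)\le R$. If there were infinitely many, their differences would give arbitrarily small $s>0$ with $K(s)\le2R$. For these,
$$\mu([0,3s])\ge\mu([0,s])+\mu([2s,3s])\ge(1+e^{-4R})\,\mu([0,s]).$$
This contradicts (M2). ∎

**The case $C^{1+\mathrm{bv}}$.** Write $\{\cdot\}$ for the fractional part. For every positive integer $N$,
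$$c_{\tau_{\{N\lambda\}}}(x)=\sum_{j=0}^{N-1}c_{\tau_\lambda}(x+j\lambda).\tag{4.1}$$
Let $N$ be a continued fraction denominator of $\lambda$. The Denjoy–Koksma inequality bounds the oscillation of this sum by twice the variation of $c_{\tau_\lambda}$ on $\mathbb R/\mathbb Z$. This contradicts Lemma 4.1. It also settles the case $\alpha(\lambda)=1$.

**The case $C^{1+\alpha}$ with $\alpha=\alpha(\lambda)<1$.** Here $\lambda^{-\alpha}=\eta$. Put
$$I_k(x)=[x-\lambda^{-k},x+\lambda^{-k}],\qquad r_k=\int_0^1\mu(I_k(x))^\alpha\,dx.$$
Since $\int_0^1\mu(I_k(x))\,dx=2\lambda^{-k}$, Jensen's inequality gives $r_k\le2\eta^k$.

*Step 1: distortion on average.* Let $\beta(x)=\{\lambda x\}$. By Rényi [Re], $\beta$ preserves a probability measure on $[0,1)$ whose density is bounded above and away from zero. Hence the images of Lebesgue measure under the iterates of $\beta$ have uniformly bounded densities.

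For $x\in[0,1)$, let $\gamma_{x,k}\in\Gamma$ be the map of slope $\lambda^k$ that sends $x$ to $\beta^kx$. Then $\gamma_{x,k}I_k(x)\supset[0,1]$. For $b\in\mathbb Z[\lambda]\cap[0,1)$, put
$$\gamma^b_{x,k}=\tau_{\beta^kb}\,\gamma_{x,k}\,\tau_{-b}.$$
This is a composition of $k$ maps of the form $y\mapsto\lambda y-n$ with $n\in\mathbb Z$, and all such maps have the same function $c$. The successive images of $I_k(x)+b$ are the intervals $I_{k-i}(\beta^ix)+\beta^ib$, which lie in $[-1,3]$. By (M3),
$$\operatorname{osc}_{I_k(x)+b}c_{\gamma^b_{x,k}}\le C\,\Sigma_k^b(x),\qquad\text{where }\ \Sigma_k^b(x)=\sum_{i=0}^{k-1}\mu\big(I_{k-i}(\beta^ix)+\beta^ib\big)^\alpha.\tag{4.2}$$
Rényi's bound and the periodicity of $\mu$ give, uniformly in $k$ and $b$,
$$\int_0^1\Sigma_k^b(x)\,dx\le C\sum_{j\ge1}r_j\le C.\tag{4.3}$$

*Step 2: $\mu$ is singular.* Suppose not. Then the distribution function of $\mu$ has a finite positive derivative on a set of positive Lebesgue measure. By (4.3) and Fatou's lemma, some $x$ in this set has $\Sigma_k^0(x)$ bounded along a subsequence. Along this subsequence, for each $0<t\le1$,
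$$\frac{\mu([0,t])}{\mu([0,1])}\le C\,\frac{\mu(\gamma_{x,k}^{-1}[0,t])}{\mu(\gamma_{x,k}^{-1}[0,1])}\longrightarrow Ct.$$
The inequality follows from (4.2), with $C$ independent of $t$. The limit follows from differentiability at $x$, since both intervals lie in $I_k(x)$. This contradicts (2.1).

So $\mu$ is singular, and $(\lambda^k\mu(I_k(x)))^\alpha\to0$ for almost every $x$. These functions are bounded in $L^{1/\alpha}([0,1])$, so their integrals tend to zero. That is,
$$r_k=o(\eta^k).\tag{4.4}$$

*Step 3: infinitely many translations of bounded distortion.* Put
$$N_k=\lceil1/r_k\rceil,\qquad b=\{N_k\lambda\},\qquad s_k=\beta^kb.$$
Then $\tau_{s_k}=\gamma^b_{x,k}\,\tau_b\,\gamma_{x,k}^{-1}$. Recall that $\gamma_{x,k}I_k(x)$ contains a full period. By (4.1), (4.2) and (M3), for every $x\in[0,1)$,
$$\operatorname{osc}c_{\tau_{s_k}}\le C\Big(\Sigma_k^0(x)+\Sigma_k^b(x)+\sum_{j=0}^{N_k-1}\mu(I_k(x)+j\lambda)^\alpha\Big).$$
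Integrating in $x$ gives $\operatorname{osc}c_{\tau_{s_k}}\le C(1+N_kr_k)\le C$.

It remains to show that the $s_k$ take infinitely many values. We have
$$s_k=\lambda^k\big(N_k\lambda-\lfloor N_k\lambda\rfloor\big)-\sum_{i=0}^{k-1}d_i\lambda^i$$
with integers $0\le d_i\le\lambda$. Apply a field embedding that sends $\lambda$ to a conjugate of modulus $\eta$. The image of $s_k$ has modulus at least
$$\eta^k\big(N_k(\lambda-\eta)-1\big)-\frac{\lambda}{1-\eta}.$$
By (4.4) this tends to infinity. We have contradicted Lemma 4.1, and Theorem A(2) is proved. ∎

## 5. Smoothing below the critical exponent

We prove Theorem A(3). Rescale so that $A\subset\mathbb Z[\lambda^{\pm1}]$. Fix $0<\alpha<\alpha(\lambda)$, and choose $L>\lambda$ with
$$\eta L^\alpha<1.$$
Choose a $C^\infty$ diffeomorphism $\Psi$ of $\mathbb R$ such that:

* $\Psi(0)=0$, and $\Psi'$ is $1$-periodic with mean $\lambda$;
* $1<\Psi'\le L$ outside $\mathbb Z$;
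* $\Psi'-1$ vanishes to infinite order at $0$.

Then $\Psi(y+k)=\Psi(y)+\lambda k$ for $k\in\mathbb Z$. The function $\kappa(t)=\min_y\int_y^{y+t}(\Psi'-1)$ is nondecreasing, and it is positive for $t>0$. We have
$$|\Psi z-\Psi y|\ge|z-y|+\kappa(|z-y|).\tag{5.1}$$
In particular, $|\Psi^nz-\Psi^ny|\to\infty$ whenever $y\ne z$.

The function $\Psi(y)-\lambda y$ is bounded, so $\lambda^{-n}\Psi^n$ converges uniformly. Its limit $h$ is continuous and nondecreasing, and it satisfies
$$h\circ\Psi=\lambda h,\qquad h(0)=0,\qquad\sup|h-\mathrm{id}|<\infty.$$
If $h(y)=h(z)$, then $\Psi^nz-\Psi^ny$ is bounded, so $y=z$. Thus $h$ is a homeomorphism that conjugates $\Psi$ to multiplication by $\lambda$.

**Proposition 5.1.** *For every $a\in\mathbb Z[\lambda^{\pm1}]$, the map $h^{-1}\tau_ah$ is a $C^{1+\alpha}$ diffeomorphism.*

*Proof.* There are integers $k_n$ with $|\lambda^na-k_n|\le C\eta^n$: for large $n$, take the trace of $\lambda^na$. Put
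$$G_n=h^{-1}\tau_{\lambda^na}h,\qquad\delta_n(y)=G_n(y)-y-k_n,\qquad e_n=\lambda k_n-k_{n+1}.$$
The functions $\delta_n$ are uniformly bounded, and $|e_n|\le C\eta^n$. The identity $\Psi G_n=G_{n+1}\Psi$ gives
$$\delta_{n+1}(\Psi y)=\Psi(y+\delta_n(y))-\Psi(y)+e_n.\tag{5.2}$$

*Uniform estimate.* Let $E_n=\sum_{j\ge n}|e_j|$. We claim that
$$\sup|\delta_n|\le E_n\le C\eta^n.\tag{5.3}$$
Suppose that $|\delta_n(y)|-E_n=t>0$ for some $y$. By (5.1) and (5.2), the quantity $|\delta_{n+j}(\Psi^jy)|-E_{n+j}$ then increases by at least $\kappa(t)$ at each step. This contradicts boundedness.

*Differentiability.* Define
$$\Theta(y,z)=\log\int_0^1\Psi'\big((1-t)y+tz\big)\,dt.$$
This function is Lipschitz on $\mathbb R^2$ and invariant under $(y,z)\mapsto(y+1,z+1)$. Off the diagonal it equals $\log\frac{\Psi z-\Psi y}{z-y}$.

Let $y\neq z$, and write $y_j=\Psi^jy$ and $z_j=\Psi^jz$. Since $|z_j-y_j|\to\infty$ and the $\delta_n$ are uniformly bounded,
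$$\frac{G_{n+j}z_j-G_{n+j}y_j}{z_j-y_j}\longrightarrow1\quad\text{as }j\to\infty.$$
Telescoping gives
$$\log\frac{G_nz-G_ny}{z-y}=\sum_{j\ge0}\Big[\Theta(y_j,z_j)-\Theta\big(y_j+\delta_{n+j}(y_j),\,z_j+\delta_{n+j}(z_j)\big)\Big].$$
By (5.3), this series of continuous functions converges uniformly on all of $\mathbb R^2$. Hence $G_n$ is a $C^1$ diffeomorphism. With $\varphi=\log\Psi'$, we obtain
$$\log G_n'=\sum_{j\ge0}w_{n+j}\circ\Psi^j,\qquad\text{where }\ w_n(y)=\varphi(y)-\varphi(y+\delta_n(y)).\tag{5.4}$$

*Hölder estimate.* By (5.3), $\sup|w_n|\le C\eta^n$. Then (5.4) gives $\sup|\delta_n'|=\sup|G_n'-1|\le C\eta^n$. Since
$$w_n'(y)=\varphi'(y)-\varphi'(y+\delta_n(y))\,(1+\delta_n'(y)),$$
we also have $\sup|w_n'|\le C\eta^n$. So the $\alpha$-Hölder seminorm of $w_n$ is at most $C\eta^n$.

The map $\Psi^j$ is $L^j$-Lipschitz. Hence the $\alpha$-Hölder seminorm of $w_j\circ\Psi^j$ is at most $C(\eta L^\alpha)^j$. These bounds are summable, so $\log G_0'$ is $\alpha$-Hölder. ∎

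It follows that $h^{-1}\gamma h$ is $C^{1+\alpha}$ for every affine map $\gamma$ with slope in $\lambda^{\mathbb Z}$ and constant term in $\mathbb Z[\lambda^{\pm1}]$.

Let $m_j$ be the identity on $(-\infty,0]$ and multiplication by $\lambda^j$ on $[0,\infty)$. Then $h^{-1}m_jh$ is the identity on the left of $0$ and $\Psi^j$ on the right. It is $C^\infty$, because $\Psi$ is infinitely tangent to the identity at $0$.

Near a breakpoint $a\in A$, a lift of an element of $T$ has the form $\gamma\, m_j\,\tau_{-a}$, with $\gamma$ as above. So all lifts become $C^{1+\alpha}$ after conjugation by $h$. They commute with $h^{-1}\tau_\ell h$. This diffeomorphism has no fixed point, so it is $C^{1+\alpha}$ conjugate to the unit translation. Passing to the quotient circle proves Theorem A(3). ∎

If $\lambda$ is an integer, we can take $k_n=\lambda^na$ for large $n$. Then $E_n=0$, so $G_0=\Psi^{-n}\tau_{k_n}\Psi^n$ is $C^\infty$. This is the construction of [GSe].

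## 6. Finite presentation and simplicity

In this section $\lambda$ is a Perron number, $\Lambda=\lambda^{\mathbb Z}$ and $A\subset\mathbb Z[\lambda^{\pm1}]$. The quotient $A/A_0=A/(\lambda-1)A$ is finite, because it is a finitely generated module over the finite ring $\mathbb Z[\lambda^{\pm1}]/(\lambda-1)$.

**Lemma 6.1.** *There is a finitely generated additive monoid $P\subset A\cap[0,\infty)$ such that $\lambda P\subset P$, and such that every positive $a\in A$ satisfies $\lambda^na\in P$ for large $n$.*

*Proof.* The group $A\cap\mathbb Z[\lambda]$ is a lattice in $V=\mathbb Q(\lambda)\otimes_{\mathbb Q}\mathbb R$. Let $\pi:V\to\mathbb R$ be the linear form that extends the inclusion $\mathbb Q(\lambda)\subset\mathbb R$. Let $M$ be the operator on $V$ induced by multiplication by $\lambda$ in $\mathbb Q(\lambda)$. Since $\lambda$ is Perron, there is an eigenvector $v_0$ with $\pi(v_0)=1$ such that $\lambda^{-n}M^nv\to\pi(v)v_0$ for all $v$.

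Choose a rational polyhedral cone that has $v_0$ in its interior and on which $\pi$ is positive away from the origin. By Gordan's lemma, its lattice points form a finitely generated monoid $P_0$. Every positive $a\in A$ satisfies $\lambda^na\in P_0$ for large $n$. In particular $\lambda^NP_0\subset P_0$ for some $N\geq1$. Take $P=P_0+\lambda P_0+\dots+\lambda^{N-1}P_0$. ∎

The *Squier complex* of a semigroup presentation has the nonempty words as vertices. Its edges are the single applications of a relation, and its squares correspond to pairs of applications at disjoint places. Concatenation of words induces an operation $\oplus$ on its fundamental groupoid, and
$$(f\oplus g)(f'\oplus g')=ff'\oplus gg'.\tag{6.1}$$
To kill a loop $q$ *in all contexts* means to attach a disc along each loop $1_u\oplus q\oplus1_v$, where $u$ and $v$ are possibly empty words. We use two known facts.

* **(a)** For a finite presentation of a finite semigroup, each component of the Squier complex has finitely presented fundamental group [GSa, Fa].
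* **(b)** A finitely generated commutative monoid has a finite complete rewriting system [Di]. Hence each of its finite presentations has finite derivation type [SOK]. This means that killing finitely many loops in all contexts makes every component of the Squier complex simply connected.

**Proof of Theorem B(1).** Take a finite presentation $\mathcal P_0$ of $P$ on nonzero generators. Each word has a *value* in $P$. For each generator $x$, choose a word $\sigma(x)$ of value $\lambda x$, and extend $\sigma$ to words by concatenation. Let $\mathcal P$ be obtained from $\mathcal P_0$ by adding the relations $x\to\sigma(x)$. Let $m_u$ be the path from a word $u$ to $\sigma(u)$ that applies these relations to all its letters.

In the Squier complex of $\mathcal P$, kill the following finitely many loops in all contexts.

1. The loops given by (b) for $\mathcal P_0$.
2. For each relation $r:u\to v$ of $\mathcal P_0$, the loop expressing $m_v\,r=r'\,m_u$. Here $r'$ is a chosen $\mathcal P_0$-path from $\sigma(u)$ to $\sigma(v)$.

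Let $\mathcal C$ be the resulting fundamental groupoid. By the first family of relations, two words of equal value are joined by a unique morphism coming from $\mathcal P_0$. We use these morphisms to identify such words. By the second family, $m_u$ then depends only on the value of $u$.

Thus $\mathcal C$ has object set $P\setminus\{0\}$. It is generated by the morphisms $1_u\oplus m_v\oplus1_w$, where $m_v:v\to\lambda v$, and
$$m_{s+t}=m_s\oplus m_t.\tag{6.2}$$
Realize $m_s$ as the linear map $[0,s]\to[0,\lambda s]$, and realize $\oplus$ as juxtaposition. This defines a functor from $\mathcal C$ to the groupoid of PL maps between intervals with slopes in $\Lambda$ and breakpoints in $A$.

*The functor is full.* Let $g:[0,s]\to[0,t]$ be such a map, with $s,t\in P$. For large $N$, all linear pieces of $x\mapsto\lambda^Ng(\lambda^{-N}x)$ have domain and image lengths in $P$. That map is therefore a juxtaposition of powers of $m$. Conjugating back by $m^N$ realizes $g$.

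*The functor is faithful.* By (6.1) and (6.2),
$$m_{u+\lambda v+w}\,(1_u\oplus m_v\oplus1_w)=(1_{\lambda u}\oplus m_{\lambda v}\oplus1_{\lambda w})\,m_{u+v+w}.$$
So conjugating a product of generators and their inverses by $m^N$ multiplies all its subscripts by $\lambda^N$.

Suppose that such a product is realized by the identity map. Subdivide the initial interval at the preimages of all division points of all factors, and carry this subdivision through the factors. After conjugation by a large power of $m$, every piece at every stage has length in $P$. By (6.2), each factor is now a juxtaposition of identities and maps $m^{\pm1}$, one for each piece. By (6.1), the product can be computed piece by piece. On each piece the exponents sum to zero, so the product is trivial in $\mathcal C$.

The vertex group of $\mathcal C$ at $s$ is therefore $F(s;A,\Lambda)$. By fullness and the Bieri–Strebel criterion, the Squier complex of $\mathcal P$ has at most $|A/A_0|$ components. So $\mathcal P$ presents a finite semigroup, and (a) applies.

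The free homotopy class of a loop $1_u\oplus q\oplus1_v$ depends only on $q$ and on the classes of $u$ and $v$ in this finite semigroup (with an identity adjoined). We have therefore killed only finitely many conjugacy classes. Hence $F(s;A,\Lambda)$ is finitely presented for $s\in P\setminus\{0\}$. By rescaling, the same holds for every positive $s\in A$.

Finally, let $T$ act on the $2$-skeleton of the simplex with vertex set $A/\ell\mathbb Z$. This complex is simply connected. By the Bieri–Strebel criterion it has finitely many orbits of cells. Each cell stabilizer is virtually a finite product of groups $F(s;A,\Lambda)$, and so is finitely presented. By Brown's theorem [Br], $T$ is finitely presented. ∎

**Proof of Theorem B(2).** Now $A=\mathbb Z[\lambda^{\pm1}]$ and $T=T_\lambda$. Let $s>0$ and $u\ge0$ lie in $A$. A *bump* $b(s,u)$ is supported on an arc with endpoints in $A$, and maps consecutive intervals of lengths $(s,u,\lambda s)$ linearly to intervals of lengths $(\lambda s,u,s)$. Call the bump *short* if the arc has length less than $1$. There are two factorizations into bumps:
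$$b(s,u+s+v):\quad(s,u,s,v,\lambda s)\to(s,u,\lambda s,v,s)\to(\lambda s,u,s,v,s),\tag{6.3}$$
$$b(s+t,u):\quad(s,t,u,\lambda t,\lambda s)\to(s,\lambda t,u,t,\lambda s)\to(\lambda s,\lambda t,u,t,s).\tag{6.4}$$

*Short bumps generate $T$.* An *expansion of size $s$* stretches an interval of length $s$ by the factor $\lambda$ and translates everything to its right. Its inverse is a *contraction of size $s$*.

An element of $F$ is obtained by a sequence of expansions on its pieces of slope greater than $1$, and a sequence of contractions on its pieces of slope less than $1$. The two sequences concern disjoint pieces, so they can be interleaved freely. They have the same total size, since total length is preserved. A move of size $s+t$ splits into moves of sizes $s$ and $t$. We may therefore arrange that the $j$th expansion and the $j$th contraction have equal size. Together they form a bump or the inverse of a bump.

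A bump of full length is a product of short ones: apply (6.4) with $s$ small, and then apply (6.3) to the outer factor. So the group generated by short bumps contains the stabilizer of every point of $A/\mathbb Z$.

For small $s>0$, the rotation by $(\lambda-1)s$ agrees with a short bump at a point of $A/\mathbb Z$, so it belongs to this group. Since $A=\mathbb Z+(\lambda-1)A$, these rotations generate a group that is transitive on $A/\mathbb Z$. Hence short bumps generate $T$.

*Simplicity.* We use Higman's commutator argument. For $x\in A/\mathbb Z$, let $S_x\cong F''$ be the second derived subgroup of the stabilizer of $x$. Any two of these simple groups intersect nontrivially. Together they generate a normal subgroup $S$ of $T$.

Let $N$ be a normal subgroup of $S$ and let $1\ne n\in N$. Choose a small arc $U$ with $nU\cap U=\emptyset$, a point $x$ outside its closure, and noncommuting $f,g\in S_x$ supported in $U$. Then $[f,g]=[[f,n],g]\in N$. So $N$ contains $S_x$, and hence every $S_y$. Thus $S$ is simple.

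By Lemma 2.1, any short bump can be conjugated by an element of $S$ so that its support is disjoint from that of any other given short bump. So $T/S$ is abelian, and $S=T'$.

*Finite index.* Assume that $\lambda^{-1}$ is not a conjugate of $\lambda$. Since $T$ is finitely generated, it suffices to show that every homomorphism $\chi:T\to\mathbb R$ vanishes.

Short bumps with the same parameters are conjugate by a rotation. By the Bieri–Strebel criterion, short bumps $b(s,u)$ and $b(\lambda s,\lambda u)$ are also conjugate. So for all $s>0$ and $u\ge0$ in $A$ we may define
$$\zeta(s,u)=\chi\big(b(\lambda^{-n}s,\lambda^{-n}u)\big)\quad\text{for large }n.$$
This function is invariant under simultaneous multiplication of $s$ and $u$ by $\lambda$. By (6.3) and (6.4),
$$\zeta(s,u+s+v)=\zeta(s,u)+\zeta(s,v),$$
$$\zeta(s+t,u)=\zeta(t,u)+\zeta(s,u+(1+\lambda)t).$$
The first identity shows that $\zeta(s,u)=Z(s,u+s)$ for a unique additive map $Z(s,\cdot):A\to\mathbb R$. Subtracting the case $u=0$ from the second identity gives $Z(s+t,u)=Z(s,u)+Z(t,u)$.

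So $Z$ extends to a $\mathbb Q$-linear map $\mathbb Q(\lambda)\otimes_{\mathbb Q}\mathbb Q(\lambda)\to\mathbb R$ that is invariant under $\lambda\otimes\lambda$. The eigenvalues of this operator are products of two conjugates of $\lambda$, and by hypothesis none of them equals $1$. Hence $Z=0$. Thus $\chi$ vanishes on all short bumps, and $\chi=0$. ∎

## References

[BS] R. Bieri, R. Strebel, *On groups of PL-homeomorphisms of the real line*, Math. Surveys Monogr. 215, AMS, 2016.

[BLT] C. Bonatti, Y. Lodha, M. Triestino, Hyperbolicity as an obstruction to smoothability for one-dimensional actions, *Geom. Topol.* 23 (2019).

[BSq] M. Brin, C. Squier, Groups of piecewise linear homeomorphisms of the real line, *Invent. Math.* 79 (1985).

[Br] K. S. Brown, Presentations for groups acting on simply-connected complexes, *J. Pure Appl. Algebra* 32 (1984).

[BMRT] J. Brum, N. Matte Bon, C. Rivas, M. Triestino, *Locally moving groups and laminar actions on the line*, arXiv:2104.14678.

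[BNR] J. Burillo, B. Nucinkis, L. Reeves, Irrational-slope versions of Thompson's groups $T$ and $V$, arXiv:2006.02401.

[CKK] J. Chang, S.-h. Kim, T. Koberda, Algebraic structure of diffeomorphism groups of one-manifolds, arXiv:1904.08793.

[Cl] S. Cleary, Regular subdivisions in $\mathbb Z[\frac{1+\sqrt5}{2}]$, *Illinois J. Math.* 44 (2000).

[DKN] B. Deroin, V. Kleptsyn, A. Navas, Sur la dynamique unidimensionnelle en régularité intermédiaire, *Acta Math.* 199 (2007).

[Di] V. Diekert, Commutative monoids have complete presentations by free (non-commutative) monoids, *Theoret. Comput. Sci.* 46 (1986).

[EK] M. Escayola, V. Kleptsyn, Critical regularity of nilpotent groups acting on one-dimensional compact manifolds, arXiv:2603.28185.

[Fa] D. Farley, Finiteness and CAT(0) properties of diagram groups, *Topology* 42 (2003).

[GSe] É. Ghys, V. Sergiescu, Sur un groupe remarquable de difféomorphismes du cercle, *Comment. Math. Helv.* 62 (1987).

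[GSa] V. Guba, M. Sapir, *Diagram groups*, Mem. Amer. Math. Soc. 130 (1997).

[KK] S.-h. Kim, T. Koberda, Diffeomorphism groups of critical regularity, *Invent. Math.* 221 (2020).

[Li] I. Liousse, Rotation numbers in Thompson–Stein groups and applications, arXiv:math/0604109.

[MW] K. Mann, M. Wolff, Reconstructing maps out of groups, arXiv:1907.03024.

[Ma] G. Margulis, Free subgroups of the homeomorphism group of the circle, *C. R. Acad. Sci. Paris* 331 (2000).

[Re] A. Rényi, Representations for real numbers and their ergodic properties, *Acta Math. Acad. Sci. Hungar.* 8 (1957).

[Sa] R. Salem, *Algebraic numbers and Fourier analysis*, Heath, 1963.

[SOK] C. Squier, F. Otto, Y. Kobayashi, A finiteness condition for rewriting systems, *Theoret. Comput. Sci.* 131 (1994).

[St] M. Stein, Groups of piecewise linear homeomorphisms, *Trans. Amer. Math. Soc.* 332 (1992).

[Wi] N. Winstone, *Bieri–Strebel groups with irrational slopes*, PhD thesis, Royal Holloway, University of London.
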